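\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\Bu}{\mathbf{u}}
\newcommand{\Bv}{\mathbf{v}}
\newcommand{\Bw}{\mathbf{w}}
\newcommand{\Bc}{\mathbf{c}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\js}[2]{\Big(\frac{#1}{#2}\Big)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
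\numberwithin{equation}{section}

\begin{document}

\title{Prime values of quartic forms in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bunyakovsky's conjecture for quartic forms in sufficiently many variables, with no hypothesis on their singularities. An irreducible quartic form which takes a positive value, has no fixed prime divisor, and cannot be written in fewer than $n_0$ variables represents infinitely many primes. Here $n_0$ is an absolute constant. The statement contains the theorem of Friedlander and Iwaniec on the infinitude of primes $a^2+b^4$, and its analogue for inhomogeneous quartics would contain Landau's problem on $a^2+1$.
\end{abstract}

\maketitle

\section{Introduction}

An irreducible polynomial should take infinitely many prime values unless a sign or a congruence prevents it. Call a form $F\in\bZ[x_1,\dots,x_n]$ \emph{admissible} if it is irreducible over $\bQ$, takes a positive value, and has no fixed prime divisor. Bunyakovsky's conjecture predicts that every admissible form represents infinitely many primes. This is known in degrees one, two and three, by the work of Dirichlet, Weber, Heath-Brown \cite{HB}, and Heath-Brown and Moroz \cite{HBM}. (Forms in more than two variables reduce to binary ones by Lemma \ref{coprime} below.)

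In degree four the conjecture is not known for a single binary form. The recent theorems of Green and Sawhney \cite{GS} and Achenjang and Woo \cite{AW} concern reducible binary forms, with one quadratic factor and several linear ones. For irreducible quartics in more variables there are results under special hypotheses. Maynard \cite{May1} treats incomplete norm forms. The circle method applies when the singular locus has large codimension: more than $48$ in the work of Birch \cite{Bi2}, and more than $24$ in that of Destagnol and Sofos \cite{DS}.

Having many variables does not bring a form within reach of the circle method. For every $n\ge5$ the values of
\begin{equation}\label{ex1}
(x_1^2+\dots+x_{n-1}^2)^2+x_n^4
\end{equation}
are exactly the numbers $a^2+b^4$. That these include infinitely many primes is the theorem of Friedlander and Iwaniec \cite{FI}. Heath-Brown and Li \cite{HBL} showed that $b$ may be taken prime, and Xiao \cite{X} replaced $a^2+b^4$ by $f(a,b^2)$ for a general binary quadratic form $f$. A different difficulty appears for
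\begin{equation}\label{ex2}
G(x_1,x_2)-(x_1^2+x_2^2)(x_3^2+\dots+x_n^2),
\end{equation}
with $G$ a binary quartic. Here one needs a prime of size $O(m^2)$ in a class modulo $m=x_1^2+x_2^2$, which the Riemann hypothesis just fails to supply.

We show that such examples account for all of the difficulty, and that they can be handled. Say that $F$ is \emph{non-degenerate} if no rational linear change of variables makes it a form in fewer than $n$ variables.

\begin{theorem}\label{MT}
There is an absolute constant $n_0$ such that every admissible non-degenerate quartic form in $n\ge n_0$ variables takes infinitely many prime values.
\end{theorem}

The form may be definite, and its singular locus is arbitrary. There is little room to weaken the other hypotheses. Without non-degeneracy the theorem would cover binary quartics. Without homogeneity it would cover $(x_1^2+\dots+x_n^2)^2+1$, and so $a^2+1$. In degree six it would cover $a^3+2b^6$ with $a\ge0$, a sequence just as sparse as $a^2+1$.

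We deduce Theorem \ref{MT} from a statement in three variables. It says that a binary quartic captures primes after any non-trivial perturbation by a positive variable of weight two.

\begin{theorem}\label{MT2}
Let $G$ be an admissible binary quartic form, $H$ an integral binary quadratic form, and $c$ an integer, with $(H,c)\ne(0,0)$. Then for every $a_0$ there are infinitely many primes of the shape
\[G(x,y)+H(x,y)\,a+c\,a^2,\qquad x,y,a\in\bZ,\quad a\ge a_0.\]
\end{theorem}

The variable $a$ will stand for a value of a quadratic form which may be definite, so its sign matters. In \cite{X} the variable $a$ is constrained only through the value of $f$, and this does not distinguish the two solutions $a$ of an equation $f(a,b^2)=t$. We therefore need the following refinement.

\begin{theorem}\label{MT3}
Let $f$ be an irreducible integral binary quadratic form such that $f(a,1)$ has no fixed prime divisor. Let $I$ be a non-empty open interval on which $f(t,1)>0$. Then for large $B$ there are $\gg B^3(\log B)^{-2}$ pairs of integers $a,b$ with $B/2<b<2B$ and $a/b^2\in I$ for which $b$ and $f(a,b^2)$ are both prime.
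\end{theorem}

The method behind Theorem \ref{MT3} is that of \cite{FI}, \cite{HBL} and \cite{X}. We give a full proof because the localization is indispensable here. The new results are Theorems \ref{MT} and \ref{MT2}. We do not obtain an asymptotic formula in Theorem \ref{MT}, we have not computed the (large) constant $n_0$, and the binary case $H=0$, $c=0$ remains open.

\subsection{Sketch of the main ideas}

If Birch's theorem does not apply to $F$, then $F$ is a sum of boundedly many reducible forms. We choose a plane on which $F$ restricts to an admissible form $G$, and expand $F(\Bx+\Bw)$ for $\Bx$ in that plane. The terms of odd degree in $\Bw$ vanish on a large subspace. The terms of even degree depend on boundedly many quadratic forms in $\Bw$, and we make their values run along a ray. This gives the polynomial in Theorem \ref{MT2}.

The danger is that the subspace also kills the even terms. We prevent this by working inside a subspace on which one of them is definite, which we find with Tverberg's theorem. When there is no such subspace, $F$ is linear, or cubic of large rank, along suitable affine subspaces, and classical results apply.

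In Theorem \ref{MT2} the case $c\ne0$ follows from Theorem \ref{MT3}. The case $c=0$ is a problem about primes in progressions at the square-root barrier. For definite $H$ we use Maynard's theorem on large moduli \cite{May2}. For $H$ of rank one the moduli are essentially squares, and we combine a zero-density estimate with a fourth moment over the residue classes.

\subsection{Organization of the paper}

Section \ref{algebra} reduces Theorem \ref{MT} to Theorem \ref{MT2}, and Section \ref{three} reduces the latter to Theorem \ref{MT3}. In Section \ref{sieve} we derive Theorem \ref{MT3} from a Type I and a Type II estimate. These are proved in Sections \ref{typeI} and \ref{typeII}, using character sum bounds from Section \ref{chars}.

\subsection*{Notation}
The letters $A$ and $\ep$ denote arbitrarily large and arbitrarily small positive constants. In Section \ref{algebra}, ``bounded'' means bounded by an absolute constant, and subspaces are rational unless we say otherwise. Afterwards implied constants may depend on all fixed data. We write $\Nm$ for the norm of an ideal and $\tau$ for the divisor function. An ideal is \emph{primitive} if no rational prime divides it.

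\section{Algebraic reduction to three variables}\label{algebra}

\begin{lemma}\label{coprime}
Let $P,P'\in\bZ[\Bx]$ be non-zero and coprime in $\bQ[\Bx]$, and suppose that $P$ has no fixed prime divisor. Then every non-empty open cone contains an integer point, outside any given thin set, at which $P$ and $P'$ take coprime values.

If $F$ is an admissible form of degree at least two, then there are $\Bu,\Bv\in\bZ^n$, with $\Bu$ outside any given proper subvariety, such that $F(x\Bu+y\Bv)$ is admissible.
\end{lemma}

\begin{proof}
Ekedahl's sieve \cite[Theorem 3.1]{Po} shows that the points with coprime values have positive density in the cone. Thin sets have density zero \cite[Chapter 13]{Se}. For the second claim apply this to $F(\Bu)$ and $F(\Bv)$ in the cone $F(\Bu)>0$. The polynomial $F(t\Bu+\Bv)$ is irreducible in $\bQ[t,\Bu,\Bv]$. By Hilbert's theorem it remains irreducible in $t$ for $(\Bu,\Bv)$ outside a thin set.
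\end{proof}

We recall the theorem of Birch \cite[Theorem 1]{Bi2}. Let $\mathbf f$ be a system of $R$ integral forms of degree $d$ in $n$ variables. Suppose that the locus $V^*\subset\mathbb C^n$ where its Jacobian has rank less than $R$ has codimension greater than $R(R+1)(d-1)2^{d-1}$. Then for a fixed small box $\mathcal B$, the number of integer solutions of $\mathbf f(\Bx)=\nu$ in $P\mathcal B$ is
\begin{equation}\label{birch}
\fS(\nu)J(P^{-d}\nu)P^{n-Rd}+O(P^{n-Rd-\delta})
\end{equation}
for some $\delta>0$, uniformly in $\nu\in\bZ^R$. The singular series and integral converge absolutely and uniformly. Thus $J$ is the continuous density of the image under $\mathbf f$ of Lebesgue measure on $\mathcal B$. Likewise $\fS=\prod_p\sigma_p$ is continuous on $\widehat\bZ^R$, where $\sigma_p$ is the continuous density of the image of Haar measure on $\bZ_p^n$. The product is positive whenever all its factors are.

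\begin{lemma}\label{smooth}
An admissible quartic form whose singular locus has codimension greater than $48$ takes infinitely many prime values.
\end{lemma}

\begin{proof}
Choose $\mathcal B$ with $F>0$ on $\mathcal B$. Then $J$ is positive at some positive number. Each $\sigma_p$ is positive at some unit, since $F$ has no fixed prime divisor. Hence $\fS\gg1$ on some reduced residue class. By \eqref{birch}, $F$ represents all large members of this class.
\end{proof}

The \emph{rank} of a system $\BQ=(Q_1,\dots,Q_R)$ of rational quadratic forms is the least rank of a non-trivial rational linear combination.

\begin{lemma}\label{quadrics}
Given $R,m\ge1$ there is an $r$ with the following property. Let $\BQ$ be a system of $R$ integral quadratic forms, of rank greater than $r$.
\begin{itemize}
\item[(i)] There is a Zariski dense set of $\Bc\in\bZ^R$ such that $\BQ(\Bw)=a\Bc$ has an integer solution for every large integer $a$.
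\item[(ii)] If $g$ is a non-zero quadratic form in $R$ variables, then $g(\BQ(\Bw))$ is definite on some subspace of dimension $m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that a non-trivial complex combination has rank at most $s$. We may take its coefficient vector to be algebraic. The span of the conjugates of this vector is defined over $\bQ$ and is spanned by at most $R$ of them. So some non-trivial rational combination has rank at most $Rs$. It follows that $V^*$ has codimension at least $r/R-R$, and \eqref{birch} applies.

A generic subspace of dimension $\operatorname{codim}V^*$ meets $V^*$ only at the origin. If $r$ is large, Brauer's theorem \cite{Br} gives a non-trivial $p$-adic zero of $\BQ$ on it for every $p$. This zero is non-singular, so $\sigma_p(0)>0$. Hence $\fS\gg1$ on $M\bZ^R$ for some $M$. We may now take any $\Bc\in M\bZ^R$ in the cone over a ball on which $J>0$.

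(ii) Put $T=2mR^2$ and suppose $r>2TR^2$. No non-trivial rational combination of the $Q_j$ vanishes on a subspace of codimension $TR^2$. We can therefore choose, one at a time, $TR$ vectors which are mutually orthogonal for every $Q_j$, and which fall into $T$ blocks such that the values of $\BQ$ on each block form a basis of $\bR^R$. Let $\mathbf s_k\ne0$ be the sum of the values on the $k$th block.

At least $mR$ of the $\mathbf s_k$ lie in one open coordinate half-space. Rescale these to lie on an affine hyperplane. Tverberg's theorem \cite{Tv} states that $(m-1)R+1$ points in an affine space of dimension $R-1$ can be split into $m$ groups whose convex hulls meet. We obtain $m$ disjoint groups of blocks and a point $\Bc_0\ne0$ which is a non-negative combination of the $\mathbf s_k$ from each group.

Each $\mathbf s_k$ is interior to the cone spanned by the values on its block. So $\Bc_0$ is interior to the cone spanned by the values on each group, and all $m$ cones contain a point $\Bc$ with $g(\Bc)\ne0$. Taking square roots of the coefficients gives mutually orthogonal real vectors $\Bw_1,\dots,\Bw_m$ with $\BQ(\Bw_i)=\Bc$. Then
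\[g\big(\BQ(t_1\Bw_1+\dots+t_m\Bw_m)\big)=g(\Bc)(t_1^2+\dots+t_m^2)^2.\]
Definiteness persists on nearby rational subspaces.
\end{proof}

We shall use the simplest case of Schmidt's \emph{regularization} \cite{Sc}. Take a space of quadratic forms of dimension at most $R$. If a non-zero member has rank at most $r$, restrict everything to its radical; this lowers the dimension of the space. Repeating, we reach a subspace of codimension at most $Rr$ on which every non-zero member has rank greater than $r$.

Suppose now that the singular locus of $F$ has codimension at most $48$. By Schmidt \cite{Sc}, $F$ is a sum of boundedly many reducible forms over $\overline\bQ$. Kazhdan and Polishchuk \cite{KP} proved that for a quartic the number of reducible summands needed over $\bQ$ is bounded in terms of the number needed over $\overline\bQ$. Thus there is an absolute constant $h$ such that
\begin{equation}\label{strength}
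F=\sum_{i\le h}L_iC_i+\sum_{i\le h}Q_i'Q_i''
\end{equation}
with rational linear forms $L_i$, cubic forms $C_i$, and quadratic forms $Q_i',Q_i''$. Write
\[F(\Bx+\Bw)=F(\Bx)+F_1(\Bx;\Bw)+F_2(\Bx;\Bw)+F_3(\Bx;\Bw)+F(\Bw),\]
where $F_j$ has degree $j$ in $\Bw$. For the rest of this section we assume Theorem \ref{MT2}.

\begin{proposition}\label{even}
There is an absolute constant $m_0$ with the following property. Let $F$ satisfy \eqref{strength}, and let $G(x,y)=F(x\Bu+y\Bv)$ be admissible, with $\Bu,\Bv\in\bZ^n$. If either $F(\Bw)$ or $F_2(\Bu;\Bw)$ is definite on a subspace of dimension $m_0$, then $F$ takes infinitely many prime values.
\end{proposition}

\begin{proof}
Put $\Bx=x\Bu+y\Bv$. As polynomials in $x,y$, the terms $F_1$, $F_2$ and $F_3$ have as coefficients four linear, three quadratic and two cubic forms in $\Bw$ respectively. Birch \cite{Bi1} proved that a given number of rational forms of given odd degrees vanish on a subspace of any prescribed dimension, once there are enough variables. So the given subspace contains a subspace $W$, of dimension as large as we please, on which $F_1$, $F_3$ and the $L_i$ vanish.

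Regularize on $W$ the span of the $Q_i'$, the $Q_i''$ and the three coefficients of $F_2$, with $r$ large enough for Lemma \ref{quadrics}(i) for all $R\le 2h+3$. If $m_0$ is large then $W$ is still non-zero. By the definiteness hypothesis, $F(\Bw)$ and $F_2(\Bu;\Bw)$ do not both vanish on it. Let $\BQ$ be a basis of the restricted span, integral on $W\cap\bZ^n$. For $\Bw\in W$ we have
\[F(x\Bu+y\Bv+\Bw)=G(x,y)+\sum_jH_j(x,y)Q_j(\Bw)+g(\BQ(\Bw)),\]
with rational quadratic forms $H_j$ and $g$ that are not all zero.

Choose $\Bc$ as in Lemma \ref{quadrics}(i) so that $H=\sum c_jH_j$ and $c=g(\Bc)$ are not both zero. Replacing $\Bc$ by a multiple makes them integral. Then $F$ takes every value $G(x,y)+H(x,y)a+ca^2$ with $a$ large, and Theorem \ref{MT2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
By Lemma \ref{smooth} we may assume \eqref{strength}. We lower the degree of $F$ along a subspace $U$ of bounded codimension, one step at a time.

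\emph{Degree four.} Regularize the $Q_i',Q_i''$ on the common kernel of the $L_i$. This gives $U$, on which $F=g(\BQ)$ with $\BQ$ of large rank. If $F$ does not vanish on $U$, then Lemma \ref{quadrics}(ii) with $m=m_0$, Lemma \ref{coprime} and Proposition \ref{even} finish the proof. So assume that $F$ vanishes on $U$.

We record one observation. If $\Bw_0$ is a non-zero integer vector, then $F(\Bx)$ and $F(\Bx+\Bw_0)$ are irreducible polynomials with the same leading form, and they are distinct by non-degeneracy. By Lemma \ref{coprime} there is an integer point $\Bx$, outside any given proper subvariety, with
\begin{equation}\label{gcd}
\gcd\big(F(\Bx),F(\Bx+\Bw_0)\big)=1.
\end{equation}

\emph{Degree three.} The cubic form $F_3(\Bx;\cdot)$ on $U$ depends linearly on $\Bx\in\bQ^n/U$. Call $\Bx$ \emph{special} if this form vanishes on a subspace of codimension at most $16$ in $U$.

Suppose that the special vectors do not span $\bQ^n$. Choose a non-special $\Bx$ satisfying \eqref{gcd} with $\Bw_0\in U$. The cubic polynomial $\phi(\Bw)=F(\Bx+\Bw)$ on $U\cap\bZ^n$ has no fixed prime divisor, and its cubic part has $h$-invariant at least $17$. By the theorem of Davenport and Lewis \cite{DL}, such a polynomial represents every integer that it represents over all $\bZ_p$.

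The cubic part is absolutely irreducible, since otherwise it would vanish on a subspace of codimension at most $3$. By the Lang--Weil bound and Hensel's lemma, $\phi$ maps onto $\bZ_p$ for all large $p$. For each remaining $p$ its image contains a non-empty open set of units. Thus $\phi$ represents a whole reduced residue class, and we are done.

Otherwise boundedly many special vectors span $\bQ^n/U$. Shrinking $U$ by a bounded codimension, we may assume that $F_3(\Bx;\Bw)=0$ for all $\Bx\in\bQ^n$ and $\Bw\in U$.

\emph{Degree two.} Now $F$ has degree at most two on each coset $\Bx+U$. Its quadratic part $F_2(\Bx;\cdot)$ depends only on the coset, so these forms span a space of bounded dimension.

Suppose that one of them has rank at least $2m_0$. The same then holds for all $\Bx$ outside a proper subvariety. Choose $\Bu$ in Lemma \ref{coprime} outside that subvariety. Then $F_2(\Bu;\cdot)$ is definite on a subspace of dimension $m_0$, and Proposition \ref{even} applies. Otherwise we shrink $U$ by a bounded codimension so that all the forms $F_2(\Bx;\cdot)$ vanish on it.

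\emph{Degree one.} If $n_0$ is large then $U$ still contains a non-zero integer vector $\Bw_0$. Choose $\Bx$ satisfying \eqref{gcd} and $F(\Bx+\Bw_0)\ne F(\Bx)$. Then $F(\Bx+t\Bw_0)$ is a non-constant linear polynomial in $t$ with coprime coefficients, and Dirichlet's theorem completes the proof.
\end{proof}

\section{Proof of Theorem \ref{MT2}}\label{three}

We assume Theorem \ref{MT3} and distinguish four cases.

\subsection{The case $c\ne0$}
The form $H^2-4cG$ is not a square in $\bQ[x,y]$, because $G$ is irreducible. By Lemma \ref{coprime} there is a point $(x_0,y_0)$ at which $G$ is positive and coprime to $2c$, and $H^2-4cG$ is not a square. The form
\[f(a,\ell)=ca^2+H(x_0,y_0)a\ell+G(x_0,y_0)\ell^2\]
is irreducible and primitive, and $f(0,1)$ is odd and positive. So Theorem \ref{MT3} applies with $I=(\eta,2\eta)$ for small $\eta>0$. We take $(x,y)=(bx_0,by_0)$ and note that $a>\eta b^2$.

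\subsection{The case $c=0$, with $H$ taking a positive value}
Choose $(x,y)$ at which $H$ is positive and coprime to $G$, and apply Dirichlet's theorem.

\subsection{The case $c=0$, with $H$ negative definite}
We use the following consequence of \cite[Corollary 1.4]{May2}. Let $\delta>0$ be sufficiently small and $X$ large. Among the $m\le X^{1/2+\delta}$ with a divisor in $[X^{0.41},X^{0.42}]$, all but $O(X^{1/2+\delta}(\log X)^{-2})$ have $\gg X/(m\log X)$ primes $p\le X$ in \emph{every} reduced class modulo $m$.

Put $T^2=X^{1/2+\delta}$. Fix a closed disc $\Omega\subset\bR^2$ on which $G>0$ and $|H|\le1$. Fix a class modulo the resultant of $G$ and $H$ on which $G$ is coprime to that resultant. At the primitive points of $T\Omega$ in this class, $G$ and $H$ are coprime.

Let $\ell\in[X^{0.083+\delta},X^{0.087+\delta}]$ be a prime modulo which $H$ splits. Since $\ell\le T^{1/2}$, it divides $H$ at $\gg T^2/\ell$ of these points. We have $\sum1/\ell\gg1$, and each value of $H$ has $O(1)$ such prime factors. Hence for $\gg T^2$ points the number $m=|H(x,y)|$ has a divisor $m/\ell\in[X^{0.41},X^{0.42}]$.

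The squares of the representation numbers of $|H|$ up to $T^2$ have sum $O(T^2\log T)$. So we obtain $\gg T^2/\log T$ distinct moduli, and one of them is not exceptional. For the corresponding point there are $\gg X^{1/3}$ primes $p\le X$ with $p\equiv G(x,y)\pmod m$. As $G(x,y)\gg X^{1+2\delta}$, each of them equals $G+Ha$ with $a\gg T^2$.

\subsection{The case $c=0$, with $H\le0$ of rank one}
After a unimodular substitution, $H=-\kappa y^2$ with $\kappa\ge1$. Write $G=g_4x^4+g_3x^3y+\cdots$. Choose $(x_0,y_0)$ with $y_0\ne0$ at which $G$ is positive and coprime to $M=\kappa y_0^2$. Fix a prime $\ell\nmid2g_4M$, and let $Y\equiv1\pmod M$ be a large power of $\ell$. Put $y=y_0Y$ and $m=\kappa y^2=MY^2$.

For a small fixed $\eta>0$, let $\mathcal X$ be the set of $x\equiv x_0\pmod M$ with $\ell\nmid x$ and $|x/Y-x_0|\le\eta$. Then $|\mathcal X|\asymp Y$. For $x\in\mathcal X$ the number $G(x,y)$ is coprime to $m$ and at least $2X$, for some $X\asymp Y^4$. It suffices to find a prime $p\in[X/2,X]$ congruent to one of these numbers modulo $m$, for then $p=G+Ha$ with $a\gg Y^2$.

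Let $w\ge0$ be smooth, non-zero and supported in $[1/2,1]$, with Mellin transform $\widetilde w$. Put $S(\chi)=\sum_{x\in\mathcal X}\chi(G(x,y))$. By the explicit formula,
\begin{multline}\label{explicit}
\varphi(m)\sum_{x\in\mathcal X}\ \sum_{k\equiv G(x,y)\,(m)}\Lambda(k)w(k/X)\\
=\widetilde w(1)X|\mathcal X|+O\Big(Y^{3+\ep}+\sum_{\chi\,(m)}|S(\chi)|\sum_{\beta+i\gamma}\frac{X^\beta}{(1+|\gamma|)^{10}}\Big),
\end{multline}
where the inner sum is over the non-trivial zeros of $L(s,\chi)$. By symmetry we need only consider $\beta\ge1/2$.

The essential point is the congruence
\[256g_4^3G(x,y)\equiv(4g_4x+g_3y)^4\pmod{Y^2}.\]
The numbers $k=4g_4x+g_3y$ are $O(Y)$ and coprime to $\ell$. If $(k_1k_2)^4\equiv(k_3k_4)^4\pmod{Y^2}$, then each of the products $k_1k_2$, $k_3k_4$ determines the other up to $O(1)$ choices. The mean square of the divisor function now gives
\[\sum_{\chi\,(m)}|S(\chi)|^4\ll Y^4(\log Y)^3.\]
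For $T\ge2$, the $L$-functions modulo $m$ have in total $\ll(mT)^{5(1-\sigma)/2}(\log mT)^{14}$ zeros with $\beta\ge\sigma$ and $|\gamma|\le T$ \cite[Theorem 12.1]{Mo}. Each of them has $O(T\log mT)$ zeros up to this height. By H\"older's inequality,
\[X^\sigma\sum_{\chi\,(m)}\ \sum_{\beta\ge\sigma,\,|\gamma|\le T}|S(\chi)|\ll XY\cdot Y^{-(1-\sigma)/4}\,T^2(\log YT)^{O(1)}.\]

The prime divisors of $m$ are fixed. So Iwaniec's zero-free region \cite{Iw} gives $1-\beta\ge(\log Y)^{-4/5}$ for $|\gamma|\le Y$. There is no exceptional zero for large $Y$, because the real characters modulo $m$ have bounded conductor. The zeros with $|\gamma|>Y$ are negligible. Hence \eqref{explicit} is $\gg XY$. Higher prime powers contribute $O(Y^{4+\ep})$, since each class modulo $m$ arises from $O(1)$ values of $x$. This proves Theorem \ref{MT2}. \qed

\section{The sieve for $f(a,p^2)$}\label{sieve}

We turn to Theorem \ref{MT3}. Write $f=f_2a^2+f_1a\ell+f_0\ell^2$ and $M_f=2f_2\operatorname{disc}f$. Choose $a_1$ with $f(a_1,1)$ coprime to $M_f$. Replace $f$ by $f(M_fa+a_1\ell,\ell)$ and transform $I$ accordingly. This does not change the prime divisors of $M_f$. So we may assume that $f$ is primitive and that $f(a,\ell)$ is coprime to $M_f$ whenever $\ell$ is.

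Let $K$ be the splitting field of $f$, and write $\operatorname{disc}f=\kappa^2d_K$ with $\kappa\ge1$. Put $\vartheta=(f_1+\kappa\sqrt{d_K})/2$ and $\fc=(f_2,\vartheta)$. By Gauss's lemma $\Nm\fc=|f_2|$. To a pair $(a,b)$ we attach
\[z=f_2a+\vartheta b^2,\qquad\fz=z\fc^{-1},\qquad\Nm\fz=|f(a,b^2)|.\]
Fix $t_0\in I$ and a non-zero smooth function $W\ge0$ on $K_\bR=K\otimes\bR$, supported close to $f_2t_0+\vartheta$. For a function $\phi$ on ideals put
\[\A(\phi)=\sum_{b\text{ prime}}\ \sum_{a\in\bZ}W(z/B^2)\,\phi(\fz).\]
Let $X=B^4$ and $\LL=\log B$. The terms of this sum have $B/2<b<2B$, $a/b^2\in I$ and $\Nm\fz\asymp X$, and $\A(1)\asymp B^3/\LL$. The ideal $\fz$ is primitive unless $b\mid a$, which happens for $O(B^2)$ pairs. We call a quantity \emph{negligible} if it is $O_A(B^3\LL^{-A})$ for every $A$. Put
\[y=\exp(\LL^{1/2}),\qquad U=X^{1/3},\qquad Z=X^{1/2}\exp(-\LL^{1/3}).\]

An ideal is \emph{rough} if it has no prime factor of norm at most $y$. Let $\rho$ be the indicator of the rough ideals, and let $\nu(p)$ count the roots of $f(\cdot,1)$ modulo $p$. The numbers
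\[V=\operatorname*{Res}_{s=1}\zeta_K(s)\prod_{\Nm\fp\le y}\Big(1-\frac1{\Nm\fp}\Big),\qquad V'=\prod_{p\le y}\Big(1-\frac{\nu(p)}p\Big)\]
are both $\asymp\LL^{-1/2}$. With $\Lambda$ and $\mu$ the usual functions on ideals, set
\[\Lambda_0=\rho\Lambda,\qquad\Lambda_1=\Lambda_0-\rho/V,\qquad\mu_0=\rho\mu.\]
As we explain in Section \ref{chars}, for $B\le t\le X^2$ one has
\begin{equation}\label{pnt}
\sum_{\Nm\fd\le t}\frac{\mu_0(\fd)}{\Nm\fd}\ll_A\LL^{-A},\qquad-\sum_{\Nm\fd\le t}\frac{\mu_0(\fd)\log\Nm\fd}{\Nm\fd}=\frac1V+O_A(\LL^{-A}).
\end{equation}
Fix a smooth non-decreasing function $\psi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\psi_U(\fn)=\psi(\Nm\fn/U)$. Let $1_\fd$ be the indicator of the multiples of $\fd$.

\begin{proposition}[Type I estimate]\label{PI}
Let $\phi_\fd\ge0$ be smooth functions with $t^j\phi_\fd^{(j)}(t)\ll_j\LL$ for $t\asymp X$ and $j\ge0$. Then the following sum is negligible:
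\[\sum_{\Nm\fd\le X^{0.7}}\rho(\fd)\tau(\fd)\Big|\A\big(\rho\,1_\fd\cdot\phi_\fd\circ\Nm\big)-\frac{V'}{\Nm\fd}\A(\phi_\fd\circ\Nm)\Big|.\]
\end{proposition}

\begin{proposition}[Type II estimate]\label{PII}
Let $\lambda$ be the restriction of $\psi_U\Lambda_1$ or of $\mu_0$ to the ideals with norm in a subinterval of $[N,2N]$, where $U\le N\le Z$. If $|\eta|\ll(\LL\tau)^{O(1)}$, then $\A(\eta*\lambda)$ is negligible.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{MT3}]
Split $\mu_0=\mu_\le+\mu_>$ at norm $U$. The functions $\mu_0$ and $\rho$ are inverse under convolution, and $\Lambda_0*\rho=\rho\log\Nm$. This gives a version of Vaughan's identity:
\begin{align*}
\psi_U\Lambda_0={}&\mu_\le*(\rho\log\Nm)-\mu_\le*\big((1-\psi_U)\Lambda_0\big)*\rho\\
&+V^{-1}(\mu_>*\rho)*(\psi_U\rho)+(\psi_U\Lambda_1)*\mu_>*\rho.
\end{align*}
Proposition \ref{PI} applies to the first three terms, with $\Nm\fd\ll X^{2/3}$. By \eqref{pnt} and partial summation, the first contributes $(V'/V)\A(1)$ up to a negligible error, and the next two are negligible.

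In the last term write $\fz=\fn_1\fn_2\fn_3$. Proposition \ref{PII} disposes of the part with $\Nm\fn_1\le Z$, and then of the part with $\Nm\fn_1>Z\ge\Nm\fn_2$. In what is left $\Nm\fn_3\ll\exp(2\LL^{1/3})$, so the rough ideal $\fn_3$ is trivial. By Proposition \ref{PI} this part is, up to a negligible error,
\[\ll V'\A(1)\sum_{Z<\Nm\fn_1\ll X/Z}\frac{|\Lambda_1(\fn_1)|}{\Nm\fn_1}\ll\LL^{-1/6}\A(1).\]
Thus $\A(\Lambda_0)\sim(V'/V)\A(1)\gg B^3/\LL$. The ideals whose norm is not prime contribute $O(X^{1/2+\ep})$, and the theorem follows.
\end{proof}

\section{Type I estimates}\label{typeI}

We follow Fouvry and Iwaniec \cite{FoI}. The input is the large sieve for roots of a quadratic congruence \cite[Proposition 3]{BBDT}:
\begin{equation}\label{roots}
\sum_{D\le d\le2D}\ \sum_{f(\nu,1)\equiv0\,(d)}\Big|\sum_{k\le T}\gamma_k\,e(\nu k/d)\Big|^2\ll(D+T)\sum_k|\gamma_k|^2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{PI}]
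A rough ideal which is not primitive is divisible by a rational prime exceeding $\sqrt y$. Such $\fd$ contribute negligibly to both terms.

Consider any primitive ideal $\fd$ coprime to $M_f$, rough or not, with norm $d\in[D,2D]$. The condition $\fd\mid\fz$ means that $a\equiv\nu b^2\pmod d$, for a root $\nu$ of $f(\cdot,1)$ modulo $d$. The pair $(d,\nu)$ determines $\fd$. Write the weight $W(z/B^2)\phi_\fd(\Nm\fz)$ as $w_\fd(a/B^2,b/B)$. Poisson summation in $a$ gives
\[\A(1_\fd\cdot\phi_\fd\circ\Nm)=\frac{B^2}d\sum_{h\in\bZ}\sum_be(\nu hb^2/d)\,\widehat w_\fd(hB^2/d,b/B),\]
the Fourier transform being in the first variable. The term $h=0$ is $\A(\phi_\fd\circ\Nm)/d+O(B^{-10})$, and the terms $|h|>DB^{\ep-2}$ give $O(B^{-10})$.

For the other terms we remove $\widehat w_\fd$ by partial summation, at a cost of $B^{O(\ep)}$. We then apply Cauchy's inequality and \eqref{roots} with $k=|h|b^2$. Here $T\ll DB^\ep$ and $\sum|\gamma_k|^2\ll DB^{2\ep-1}$. Summed over $\fd$, the error is $\ll B^{3/2+O(\ep)}D^{1/2}$. This saves a power of $B$ for $D\le X^{0.72}$.

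Finally, $\fz$ is rough exactly when $\Nm\fz$ has no prime factor $p\le y$. For a square-free product $e$ of such primes, $e\mid\Nm\fz$ holds exactly when $\fz$ is divisible by a primitive ideal of norm $e$, and this ideal is unique. The fundamental lemma of the sieve, with level $X^{0.02}$, now gives the proposition.
\end{proof}

\section{Type II estimates}\label{typeII}

\subsection{Preliminary steps}

For $\beta=(r,s)\in\bZ^2$ put $[\beta]=(s/r)$, the Jacobi symbol, if $r,s>0$ and $r$ is odd. Put $[\beta]=0$ otherwise. For primitive $\beta_1,\beta_2$ with $\Delta=\det(\beta_1,\beta_2)\ne0$ there is a unique unit $\omega$ modulo $\Delta$ with
\[\beta_2\equiv\omega\beta_1\pmod\Delta.\]
We write $k'$ for the odd part of $|k|$. The next lemma is the reciprocity law of \cite[Section 17]{FI}.

\begin{lemma}\label{recip}
If $\beta_1,\beta_2$ as above have positive coordinates, and $r_1\equiv r_2\pmod8$ are odd, then $(\omega/\Delta')=[\beta_1][\beta_2]$.
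\end{lemma}

\begin{proof}
Replacing each $r_i$ by $r_i+8ts_i$ with $t\ge0$ changes neither side. So we may assume $(r_1,\Delta)=1$, whence $(r_2,\Delta)=(r_1,r_2)=1$. Since $r_1r_2\equiv1\pmod8$, quadratic reciprocity gives
\[\js\omega{\Delta'}=\js{r_1r_2}{\Delta'}=\js\Delta{r_1r_2}=\js{-r_2s_1}{r_1}\js{r_1s_2}{r_2}=[\beta_1][\beta_2].\qedhere\]
\end{proof}

Let $v$ be a bounded function supported on the primitive vectors with $|\beta|^2\asymp N$. We call $v$ \emph{uniform} if, for every $A$,
\begin{equation}\label{unif}
\sum_{\substack{\beta\in\R\\\beta\equiv\beta_0\,(q)}}v(\beta)\ll_AN\LL^{-A},\qquad\sum_{\substack{\beta\in\R\\\beta\equiv\beta_0\,(q)}}v(\beta)[\beta]\ll_AN\LL^{-A}
\end{equation}
for all convex sets $\R$ and all residue classes, and if the same holds after any signed permutation of the coordinates. Let $c$ be the indicator of the numbers $\kappa b^2$ with $b\in(B/2,2B)$ prime.

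\begin{proposition}\label{det}
Let $U\le N\le Z$ and $M=X/N$, and let $v$ be uniform. Let $u$ be supported on $|\alpha|^2\ll M$, with $\sum|u(\alpha)|^2\ll M\LL^{O(1)}$. Then the following sum is negligible:
\[\sum_{\alpha,\beta\in\bZ^2}u(\alpha)v(\beta)\,c(\det(\alpha,\beta)).\]
\end{proposition}

\begin{proof}[Deduction of Proposition \ref{PII}]
Write $\fz=\fm\fn$, where $\fn$ carries the weight $\lambda$. We may take $\fn$ primitive and fix its ideal class. Then $\fn=\beta\fB^{-1}$ for a fixed ideal $\fB$, with $\beta\in\fB$ in a fundamental domain for the units which is a finite union of sectors. Also $z=\alpha\beta$ with $\alpha\in\fB^{-1}$.

The pairing $(\alpha\beta-\bar\alpha\bar\beta)/\sqrt{d_K}$ between $\fB^{-1}$ and $\fB$ is unimodular. So it equals $\det(\alpha,\beta)$ in suitable bases. The number $\alpha\beta$ has the shape $f_2a+\vartheta b^2$ exactly when it lies in $\bZ f_2+\bZ\vartheta$ and $\det(\alpha,\beta)=\kappa b^2$. The first condition depends only on the classes of $\alpha$ and $\beta$ modulo $f_2\kappa$, and we fix these classes.

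We separate the variables in $W(\alpha\beta/B^2)$ by Fourier inversion on $K_\bR^\times$. The characters with frequency greater than $\LL$ contribute negligibly. For the others, cut the support of $\beta$ into squares of side $\sqrt N\LL^{-A}$. Lemma \ref{cancel} below then shows that the coefficient of $\beta$, divided by $\LL$, is uniform. Proposition \ref{det} now applies.
\end{proof}

We now prove Proposition \ref{det}. By splitting the sum and making a signed permutation, we may suppose that $v$ is supported on one class modulo $8\kappa$, with $r,s>0$ and $r$ odd. Let $\Phi\ge0$ be a suitable smooth function of compact support. By Cauchy's inequality it is enough to show that
\begin{equation}\label{Sigma}
\sum_{\beta_1,\beta_2}v(\beta_1)\overline{v(\beta_2)}\sum_\alpha\Phi\Big(\frac\alpha{\sqrt M}\Big)c(\det(\alpha,\beta_1))\,c(\det(\alpha,\beta_2))\ll_AB^2N\LL^{-A}.
\end{equation}
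The terms with $\Delta=0$ have $\beta_1=\beta_2$ and contribute $O(NB\sqrt{M/N})=O(B^3)$, which is acceptable. Each other value of $\Delta$ arises from $O(N)$ pairs $\beta_1,\beta_2$. If $\det(\alpha,\beta_i)=\kappa b_i^2$, then
\begin{equation}\label{cramer}
\Delta\alpha=\kappa(b_2^2\beta_1-b_1^2\beta_2).
\end{equation}
We have $8\kappa\mid\Delta$. With $m=|\Delta|/\kappa$, the vector $\alpha$ defined by \eqref{cramer} is integral exactly when
\begin{equation}\label{cong}
b_2^2\equiv\omega b_1^2\pmod m.
\end{equation}

Suppose that $b_1=b_2=b$, and write $\beta_2-\beta_1=g\delta$ with $\delta$ primitive. By \eqref{cramer}, $\det(\beta_1,\delta)$ divides $\kappa b^2$. Given $b$ and $\delta$, there are $O(\sqrt N/|\delta|)$ choices for each of $g$ and $\beta_1$. So these terms contribute $O(BN\LL)$. By \eqref{cong} they include all terms with $(b_1b_2,m)>1$.

Next put $L=\LL^{A+2}$, and consider the terms with $b_1\ne b_2$ and $|\Delta|\le2N/L$. By \eqref{cramer},
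\[b_2/b_1=(|\beta_2|/|\beta_1|)^{1/2}+O(1/L).\]
So the primitive vector $(b_1,b_2)$ lies in a triangle of area $O(B^2/L)$ with a vertex at the origin. By \eqref{cong} it lies in one of $O(\tau(m))$ lattices of index $m$. Each lattice has $O(1+B^2/(Lm))$ pairwise non-proportional vectors in the triangle. The total is $O(N^2\LL+B^2N\LL^2/L)$, which is acceptable.

We may therefore insert the factor $\psi(L|\Delta|/N)$ in \eqref{Sigma} and detect \eqref{cong} by characters modulo $m$. Consider
\[\frac Nm\,\psi(L|\Delta|/N)\,\Phi(\alpha/\sqrt M).\]
This is a smooth function of the bounded variables $\beta_i/\sqrt N$ and $b_i/B$, and its derivatives of order $j$ are $\ll L^{O_j(1)}$. We separate the variables by Fourier inversion. All the estimates below depend polynomially on the frequencies, so this costs $L^{O(1)}$.

Linear phases preserve uniformity, by partial summation over half-planes. Put $P_i(\chi)=\sum_b\chi(b)e(\xi_ib/B)$, summed over the primes in $(B/2,2B)$. It remains to prove that
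\begin{equation}\label{T}
\sum_{\beta_1,\beta_2}v_1(\beta_1)v_2(\beta_2)\frac m{\varphi(m)}\sum_{\chi\,(m)}\chi(\omega)P_1(\chi^2)P_2(\bar\chi^2)\ll_{A'}B^2N^2\LL^{-A'}
\end{equation}
for uniform $v_1,v_2$ and every $A'$. The smooth function above vanishes for $|\Delta|<N/L$. So we are free to sum over $|\Delta|\ge N/L$ for the non-real characters, and over all $\Delta\ne0$ for the real ones.

\subsection{Non-real characters}

Fix $\Delta$ and the class of $\omega$ modulo $\Delta$. Then $(r_1,r_2)$ and $(s_1,s_2)$ form a basis of a given lattice of determinant $|\Delta|\ge N/L$. If this lattice has a basis of length $O(\sqrt N)$, then it has $O(L)$ vectors of that length. So there are $O(L^2)$ pairs $\beta_1,\beta_2$, and orthogonality gives
\[\sum_{\chi\,(m)}\Big|\sum_{\det(\beta_1,\beta_2)=\Delta}v_1(\beta_1)v_2(\beta_2)\chi(\omega)\Big|^2\ll L^2N^2.\]

Passing to primitive characters changes $P_i$ by $O(1)$. The large sieve bounds the sum of $|P_i|^4$ over primitive characters of conductor in $[D,2D]$ by $O((D^2+B^2)B^2)$. For conductors below a power of $\LL$ we use the Siegel--Walfisz theorem instead. Each such character induces characters to $O(N/D)$ of our moduli, and so
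\[\sum_{m\ll N}\ \sum_{\chi\ne\chi_0\,(m)}|P_i(\chi)|^4\ll_{A''}N^2B^2\LL+NB^4\LL^{-A''}\ll_{A''}NB^4\LL^{-A''}\]
for every $A''$. The last step uses $N\le Z$.

A character modulo $m$ has at most $2\tau(m)$ square roots. By Cauchy's inequality, the non-real characters contribute $\ll L\LL^2B^2N^2\LL^{-A''/2}$ to \eqref{T}, as required.

\subsection{Real characters}

Here $P_i(\chi^2)$ is independent of $m$, up to $O(1)$. Since $8\mid m$ and $\omega\equiv1\pmod8$, we have
\[\frac m{\varphi(m)}\sum_{\chi^2=\chi_0}\chi(\omega)=4\sum_{e\mid m}\frac{\mu^2(e)}{\varphi(e)}\prod_{p\mid m,\ p>2}\Big(1+\js\omega p\Big).\]
Summed over $\beta_1,\beta_2$, the terms with $e>E$ give $O(N^2\LL^3/E)$. So we may take $e\le\LL^{O(1)}$. Split $\beta_1,\beta_2$ into classes modulo $q=8\kappa^2e$. This fixes the condition $e\mid m$ and the factors with $p\mid q$. It now suffices to save an arbitrary power of $\LL$ over $N^2$ in
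\[\sum_{\Delta\ne0}v_1(\beta_1)v_2(\beta_2)\sum_{d\mid\Delta,\ (d,q)=1}\mu^2(d)\js\omega d.\]
As in \cite{FI} and \cite{HBL}, there are three ranges. Let $Y$ be a large power of $\LL$.

\emph{Small $d$.} For $d\le Y$, fix $\beta_1$ and split $\beta_2$ into classes modulo $d$. The first estimate in \eqref{unif} then applies.

\emph{Middle $d$.} Let $Y<d\le N/Y$. We use \cite[Proposition 14.1]{FI}, summed over dyadic boxes. For bounded $\gamma_{rs}$ supported on $0<r,s\ll\sqrt N$ with $(r,2s)=1$, it gives
\begin{multline}\label{FI14}
\sum_{\substack{D<d\le2D\\d\text{ odd}}}\ \sum_{t\,(d)}\Big|\sum_{s\equiv tr\,(d)}\gamma_{rs}\js rd\Big|^2\\
\ll\big(D+D^{-1/2}N+D^{1/3}N^{2/3}+N^{23/24+\ep}\big)N\LL^{O(1)}.
\end{multline}
Since $d\mid\Delta$, we have $(r_1,d)=(r_2,d)=g$, say. Only $O(N^2Y^{-1/4})$ pairs have $(r_1,r_2)>Y^{1/4}$. By Cauchy's inequality, the terms with $g>Y^{1/4}$ contribute $O(N^2\LL^2Y^{-1/8})$.

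For smaller $g$ write $d=gd_1$. The conditions on $\beta_1,\beta_2$ become $g\mid r_i$, $(r_i,d_1)=1$ and $\bar r_1s_1\equiv\bar r_2s_2\pmod{d_1}$, and
\[\js\omega d=\js{s_1s_2}g\js{r_1r_2}{d_1}.\]
We restore the terms $\Delta=0$ at a cost of $O(N^2/Y)$. Then we apply Cauchy's inequality and \eqref{FI14} for each $g$, with $Y^{3/4}<d_1\le N/Y$. The total is $O(N^2\LL^{O(1)}Y^{-1/12})$.

\emph{Large $d$.} Let $d>N/Y$, so that $|\Delta|=dk$ with $k\ll Y$. By Lemma \ref{recip},
\[\js\omega d=[\beta_1][\beta_2]\js\omega{k'}.\]
Write $\mu^2(d)=\sum_{j^2\mid d}\mu(j)$. The terms with $j>Y^2$ contribute $O(N^2/Y)$. For the others fix $\beta_1$, $k$ and $j$. The condition $|\Delta|>kN/Y$ puts $\beta_2$ in one of two half-planes. The remaining conditions, and the symbol $(\omega/k')$, depend only on $\beta_2$ modulo $kqj^2$. The second estimate in \eqref{unif} now applies. This proves \eqref{T}, and with it Proposition \ref{det}. \qed

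\section{Character sums}\label{chars}

It remains to establish the uniformity used in the deduction of Proposition \ref{PII}. The second half of the following lemma is a form of the theorem of Friedlander and Iwaniec on the spin of Gaussian primes \cite{FI}; see also \cite[Section 11]{X}.

\begin{lemma}\label{cancel}
Fix an ideal $\fB$, a basis identifying it with $\bZ^2$, and a compact set $\mathcal C\subset K_\bR^\times$. Let $\lambda$ be $\Lambda_1$ or $\mu_0$, and let $B\le N\le X$. Then both estimates \eqref{unif} hold for $v(\beta)=\lambda(\beta\fB^{-1})$ and all convex $\R\subset\sqrt N\,\mathcal C$. They also hold with $\beta$ restricted to primitive vectors.
\end{lemma}

\begin{proof}
The estimates are trivial unless $q\le\LL^{O(1)}$. Imprimitive vectors contribute $O(N\LL y^{-1/2})$, since $\lambda$ is supported on rough ideals.

The first estimate is classical. Smooth the indicator of $\R$ and expand it, together with the congruence condition, in unitary Hecke characters $\xi$ of conductor and frequency $\LL^{O(1)}$. Put $E(s)=\prod_{\Nm\fp\le y}(1-\xi(\fp)\Nm\fp^{-s})$. The Dirichlet series of $\rho\xi$, $\mu_0\xi$ and $\Lambda_0\xi$ are $L(s,\xi)E(s)$, its reciprocal, and its negative logarithmic derivative.

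In the region $\Re s\ge1-\LL^{-1/2}$, $|\Im s|\le\exp(\LL^{1/3})$, the functions $E^{\pm1}$ and $E'/E$ are $\ll\LL^{O(1)}$. The standard zero-free region and Siegel's bound (see \cite{Mi} and \cite[Chapter 5]{IK}) give the same for $L^{\pm1}$ and $L'/L$, away from a possible pole. That pole cancels in the series of $\Lambda_1\xi$, by the definition of $V$. Perron's formula now gives the first estimate. With $\xi$ trivial it also gives \eqref{pnt}.

For the second estimate we may assume that $8\mid q$, that $r$ is odd on the class $\beta_0$, and that $\R$ lies in the positive quadrant. Let $\theta(\fn)$ be the sum of $[\beta]$ over the $O(1)$ vectors in \eqref{unif} with $\beta\fB^{-1}=\fn$.

\emph{Linear sums.} For $\Nm\fd\le N$ and $j=0,1$ we claim that
\begin{equation}\label{lin}
\sum_{\fd\mid\fn}\theta(\fn)(\log\Nm\fn)^j\ll N^{3/4+\ep}.
\end{equation}
For fixed $r$, the variable $s$ runs over an interval in a class modulo a divisor $q_1$ of $q\Nm\fd$, with $q_1$ independent of $r$. The P\'olya--Vinogradov inequality bounds the sum over $s$ by $O(N^{1/4+\ep})$, unless $r$ is a square times a divisor of $q_1$. There are $O(N^{1/4+\ep})$ such $r$, and \eqref{lin} follows.

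Let $\lambda^+$ be the upper bound weights of the fundamental lemma, of level $N^{1/20}$. Then $1*\lambda^+-\rho$ is non-negative, and its sum up to norm $t\ge N^{1/2}$ is $O_A(t\LL^{-A})$. Together with \eqref{lin} this gives
\[\sum_{\Nm\fd\le N^{1/10}}\tau(\fd)\Big|\sum_\fn\rho(\fn)\theta(\fd\fn)(\log\Nm\fn)^j\Big|\ll_AN\LL^{-A}.\]
In particular the sum of $\rho\theta$ is acceptable. For $\Lambda_0$ and $\mu_0$ we apply Vaughan's identity within the rough ideals, with both parameters equal to $N^{1/20}$. We are left with sums
\[\sum_{\fm,\fn}x(\fm)x'(\fn)\theta(\fm\fn),\qquad\Nm\fm\asymp C,\quad\Nm\fn\asymp D,\quad CD\asymp N,\quad C\ge D\gg N^{1/20}.\]
The coefficients are $\ll(\LL\tau)^{O(1)}$, and we may suppose that they are supported on rough primitive ideals.

\emph{Bilinear sums.} Fix the class of $\fm$ and an integral ideal $\fG$ in the inverse class. Write $\fm\fG=(\gamma)$, with both conjugates of $\gamma$ of size $\asymp\sqrt C$. Then $\beta=\gamma\delta$, with $\delta\in\fB\fG^{-1}$ and $\fn=\delta\fG\fB^{-1}$.

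Split $\gamma$ and $\delta$ into \emph{cells}, each a class modulo $q$ inside a square of relative size $1/Y$, where $Y$ is a large power of $\LL$. The pairs of cells whose products straddle the boundary of $\R$ contribute $O(N\LL^{O(1)}Y^{-1/2})$. So it suffices to save a power of $N$ for one pair of cells whose products all lie in $\R$ and in the class $\beta_0$.

For $\gamma_1,\gamma_2,\delta$ in these cells we claim that
\begin{equation}\label{twist}
[\gamma_1\delta][\gamma_2\delta]=\epsilon(\gamma_1,\gamma_2)\js{\gamma_1\gamma_2}{\bar\fn}.
\end{equation}
Here the last factor is the quadratic residue symbol of $K$, and $\epsilon=\pm1$ does not depend on $\delta$.

If some $\gamma_i$ has a factor in common with $\bar\fn$, then $\gamma_i\delta$ is imprimitive and both sides vanish. The case $\gamma_1=\gamma_2$ is trivial. Otherwise both $\gamma_i\delta$ are primitive. Let $h\ne0$ be the determinant of $\gamma_1,\gamma_2$ in $\fG$, and write $\gamma_2\equiv\omega_0\gamma_1\pmod{h\fG}$. Multiplication by $\delta$ embeds $\fG$ in $\fB$ with index $\Nm\fn$. So the pair $\gamma_1\delta,\gamma_2\delta$ has $|\Delta|=|h|\Nm\fn$ and $\omega\equiv\omega_0\pmod h$. Moreover
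\[\gamma_2-\omega\gamma_1\in\Nm\fn\cdot\delta^{-1}\fB=\bar\fn\fG,\]
so that $(\omega/\Nm\fn)=(\gamma_1\gamma_2/\bar\fn)$. Lemma \ref{recip} now gives \eqref{twist}, with $\epsilon=(\omega_0/h')$.

Let $S$ be the sum over our pair of cells. Apply Cauchy's inequality in $\delta$, use \eqref{twist}, and put $g=\gamma_1\gamma_2$. Each $g$ arises $O(N^\ep)$ times. A second application of Cauchy's inequality gives
\[|S|^4\ll N^\ep C^2D^2\sum_{\fn_1,\fn_2}\Big|\sum_{g\in\mathcal O_K}\Phi(g/C)\js g{\bar\fn_1\bar\fn_2}\Big|\]
for a smooth compactly supported $\Phi\ge0$.

There are $O(D^{1+\ep})$ pairs for which $\fn_1\fn_2$ is a square, and for these the inner sum is $O(C^2)$. For the other pairs the character is non-principal, to a modulus of norm $O(D^2)$. Poisson summation and the evaluation of Gauss sums then bound the inner sum by $O(D^{1+\ep})$. Since $D\le C$, we obtain
\[|S|^4\ll N^\ep C^2D^2(C^2D+D^3)\ll N^{4+\ep}D^{-1}.\]
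This saves a power of $N$. The lemma follows, and the proofs of Theorems \ref{MT3}, \ref{MT2} and \ref{MT} are complete.
\end{proof}

\end{document}
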